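\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}

\title{Euclidean dimension of Liouville geodesics for small $\gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\en}{\mathscr{E}}
\newcommand{\dir}{\mathscr{D}}
\newcommand{\pol}{\mathscr{P}}
\newcommand{\good}{\mathscr{G}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\esp}{\mathbb{E}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\begin{abstract}
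Distances in $\gamma$-Liouville quantum gravity obey a fixed point
equation similar to that of a Mandelbrot cascade, with weights close
to~1 when $\gamma$ is small. By closing a moment inequality and then
linearizing, as Barral, Peyri\`ere and Wen did for cascades, we obtain
a functional central limit theorem for the metric.

The next order of the expansion governs the geodesics. We prove that
almost surely all of them have Euclidean Hausdorff and Minkowski
dimensions $1+(c+o(1))\gamma^{4/3}$ as $\gamma\to0$, where $c>0$ is
given by a variational problem in a Brownian potential. The Hausdorff
dimension was known to exceed~1 and to be $1+O(\gamma)$.
\end{abstract}

\maketitle

\section{A fixed point equation}\label{setting}

Identify $\R^2$ with $\C$, and write $B_R$ for the closed disc of
center~0 and radius~$R$. Let $h$ be the whole-plane Gaussian free
field, with covariance
$$\log\frac{\max(1,|z|)\max(1,|w|)}{|z-w|}.$$
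Modulo additive constants, its law is invariant under similarities.
If $\nu$ is a compactly supported signed measure of total mass~0 and
finite energy, the variance of $\langle h,\nu\rangle$ is
\begin{equation}\label{energy}
\en(\nu)=-\iint\log|z-w|\,\nu(\dif z)\nu(\dif w)
=\frac1{2\pi}\int\frac{|\widehat\nu(k)|^2}{|k|^2}\,\dif k
=\sup_{\|\varphi\|_\nabla\le1}\langle\varphi,\nu\rangle^2 .
\end{equation}
Here $\|\varphi\|_\nabla^2=(2\pi)^{-1}\int|\nabla\varphi|^2$, and
$\varphi$ may range either over $C_c^\infty(\C)$ or over the Lipschitz
functions.

For $0<\gamma<2$, let $d_\gamma$ be the dimension of
$\gamma$-Liouville quantum gravity, and set $\xi=\gamma/d_\gamma$ and
$Q=2/\gamma+\gamma/2$. About $d_\gamma$ we only use the bounds
$2<d_\gamma\le2+\sqrt2\gamma+\gamma^2/2$ of~\cite{DGw}. They give
\begin{equation}\label{xiQ}
\xi\sim\gamma/2\quad\text{and}\quad \xi Q=1+O(\xi)
\qquad(\gamma\to0).
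\end{equation}

The Liouville metric $D=D_h$ was constructed in~\cite{DDDF,GM}. It has
the following properties, the last one being contained in Theorems~1.8
and~1.10 of~\cite{DFGPS} (see~\cite{DFGPS,GM} for the others).
\begin{enumerate}
\item[(D1)] Almost surely, $D$ induces the usual topology of $\C$, and
any two points are joined by a geodesic, i.e., a path whose $D$-length
is their distance.
\item[(D2)] If $U$ is open, the internal metric of $U$ (the infimum of
the lengths of paths in $U$) is determined by $h|_U$.
\item[(D3)] Almost surely, for every continuous function $\varphi$,
$D_{h+\varphi}(z,w)$ is the infimum, over the paths from $z$ to $w$,
of the integral of $e^{\xi\varphi}$ with respect to $D_h$-length.
\item[(D4)] If $S(z)=uz+u'$ with $u\in\C\setminus\{0\}$, then almost
surely $D_h(S\,\cdot,S\,\cdot)=|u|^{\xi Q}D_{h\circ S}$.
\item[(D5)] $\esp D(0,1)^p<\infty$ for every real $p<4/(\gamma\xi)$.
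\end{enumerate}
The metric is defined up to a deterministic factor, which we fix by
requiring $\esp\log D(0,1)=0$.

Let $X(z,w)$ be the integral of $h$ along the segment $[z,w]$. For
$z\ne w$, let $H(z,w)=X(z,w)/|z-w|$ be the corresponding mean value,
and define $Y(z,w)$ by
\begin{equation}\label{defY}
D(z,w)=|z-w|^{\xi Q}\exp\bigl(\xi H(z,w)+Y(z,w)\bigr).
\end{equation}
By (D3), adding a constant to $h$ does not change $Y(z,w)$. So, by
(D4), each $Y(z,w)$ has the law of the centered variable $Y=Y(0,1)$.

Given an integer $b\ge2$, we call \emph{polygon} a real sequence
$f=(f_0,\dots,f_b)$ with $f_0=f_b=0$. Its vertices, slopes and weights
are
$$z_j=j/b+if_j,\qquad v_j=b(f_{j+1}-f_j),\qquad W_j=(1+v_j^2)^{1/2}.$$
With $\av$ standing for the average over $0\le j<b$, its excess length
and its Dirichlet energy are
$$\tau(f)=\av W_j-1\qquad\text{and}\qquad
\dir(f)=\tfrac12\av v_j^2\ge\tau(f).$$
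We abbreviate $H(z_j,z_{j+1})$ and $Y(z_j,z_{j+1})$ to $H_j$ and
$Y_j$. A geodesic from 0 to~1 meets every line $\Re z=j/b$, whence
$D(0,1)=\min_f\sum_jD(z_j,z_{j+1})$. In other terms,
\begin{equation}\label{fixed}
e^{Y}=\inf_f\ b^{-\xi Q}\sum_{0\le j<b}
W_j^{\xi Q}\,e^{\xi(H_j-H(0,1))}\,e^{Y_j},
\end{equation}
where $f$ may be restricted to rational values.

Apart from the infimum, this has the form of the equation satisfied by
the total mass of a Mandelbrot cascade. Barral, Peyri\`ere and
Wen~\cite{BPW} studied the latter along a sequence of weights tending
to~1. They bound the normalized fluctuation by a moment inequality
which closes on itself, and then keep only the linear part of the
equation, so that the multiplicative cascade turns into an additive
Gaussian one. We follow this plan. The $Y_j$ are not independent, and
Gaussian concentration will replace the moment computations
of~\cite{BPW}. At first order, we obtain the fluctuations in the
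theorem of Kavvadias~\cite{Ka}, according to which $D$ tends to the
Euclidean metric as $\gamma\to0$.

\begin{theorem}[Functional CLT]\label{th1}
The process $X$ has a continuous version and, as $\gamma\to0$,
$$\frac{D(z,w)-|z-w|^{\xi Q}}{\xi}\longrightarrow X(z,w)$$
in probability, uniformly on the compact subsets of $\C^2$.
\end{theorem}

Our main concern is the Euclidean dimension of the geodesics, whose
determination is one of the standing problems of the subject
(see~\cite{GM,DDG}). Gwynne and Pfeffer~\cite{GP1,GP2} obtained the
upper bound $\xi\bigl(Q-\xi+\sqrt{4-2\xi Q+\xi^2}\bigr)$, which is
$1+O(\gamma)$; see~\cite{CP} for recent refinements of their length
estimates. Fan and Goswami~\cite{FG} proved that the dimension
exceeds~1, after a result of Ding and Zhang~\cite{DZ} on a discrete
model. To our knowledge, even the order of magnitude of the excess
over~1 was unknown. The exponent $4/3$ entered the subject with the
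bound $d_\gamma-2\ge c\gamma^{4/3}/\log(1/\gamma)$ of Ding and
Goswami~\cite{DGo}, which comes from the construction of short paths
and does not describe the shortest ones.

The answer involves a constant which we now define. Let
$\beta_1,\dots,\beta_{b-1}$ be independent two-sided Brownian motions,
and set
\begin{equation}\label{defB}
\B(f)=b^{-1/2}\sum_{0<j<b}\beta_j(f_j),\qquad
\Phi(E)=\max\{\B(f)\ :\ \dir(f)\le E\}.
\end{equation}
Otto, Palmieri and Wagner \cite[Theorem~2]{OPW} proved that there is a
number $\alpha\in(0,\infty)$ such that, as $b\to\infty$ along the
powers of~2,
\begin{equation}\label{opw}
\esp\max_f\bigl(\B(f)-\dir(f)\bigr)\sim\alpha\log b
\quad\text{and}\quad
\esp\Phi(1)\sim4\Bigl(\frac\alpha3\log b\Bigr)^{3/4}.
\end{equation}
(Their heights are our $bf_j$.) They also showed that the maximizer
has energy about $\frac\alpha3\log b$, which is the origin of the
factor $1/3$ below. The power $3/4$ goes back to~\cite{LS,DW};
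see~\cite{OP} for a quantitative study and~\cite{COP} for the related
isoperimetric problem.

Call \emph{near-geodesic} a non-constant path of which every subarc
has $D$-length at most $1+\xi/2$ times the $D$-distance between its
endpoints. Such a path is a simple arc, and every non-constant
geodesic is a near-geodesic. We denote by $\dim_H$ and
$\overline{\dim}_M$ the Hausdorff and upper Minkowski dimensions for
the Euclidean metric.

\begin{theorem}[Dimension of geodesics]\label{th2}
Set $\displaystyle c=\frac\alpha3\Bigl(\frac\pi2\Bigr)^{2/3}$. For
every $\varepsilon>0$ there exists $\gamma_0>0$ such that, if
$\gamma<\gamma_0$, then almost surely every non-constant geodesic $P$,
and more generally every near-geodesic, satisfies
\begin{equation}\label{main}
1+(c-\varepsilon)\gamma^{4/3}\le\dim_HP\le\overline{\dim}_MP
\le1+(c+\varepsilon)\gamma^{4/3}.
\end{equation}
\end{theorem}

The estimates behind Theorem~\ref{th1} allow us, in
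Section~\ref{first}, to find the length of the polygons which nearly
realize the infimum in~\eqref{fixed}. In Section~\ref{iterate} this is
repeated at all scales, along all geodesics at once.
Section~\ref{other} deals with perturbations of the field.

\section{Proof of Theorem~\ref{th1}}

From now on $\gamma$ is assumed small enough. The letter $C$ denotes
constants independent of $\gamma$, and the symbols $O$ and $o$ refer
to deterministic bounds as $\gamma\to0$.

Set $M(q)=\esp e^{q|Y|}$. By (D5), \eqref{xiQ} and the Cauchy--Schwarz
inequality, $M(q)$ is finite for $0\le q\le\xi^{-11/8}$. We need a
bound whose dependence on $\gamma$ is explicit. The copies of $Y$ at
all scales will control a geodesic, and this geodesic will control the
gradient of $Y$. (A bootstrap in the same spirit, for the variance, is
used in~\cite{DDDF}.)

For $z\ne w$, set
$$Z(z,w)=\log\frac{D(z,w)}{|z-w|}
=(\xi Q-1)\log|z-w|+\xi H(z,w)+Y(z,w).$$
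Integrating the covariance of $h$ gives
\begin{equation}\label{varH}
\var H(z,w)\le\log\frac1{|z-w|}+\frac32+2\log\max(1,|z|,|w|).
\end{equation}
For $j\ge1$, the set $\Lambda_j=2^{-j}\Z^2\cap B_{2^j}$ has at most
$C2^{4j}$ points. If $z$ and $w$ are two of them, \eqref{xiQ},
\eqref{varH} and the Cauchy--Schwarz inequality yield
$\esp e^{|Z(z,w)|/2\xi}\le e^{Cj}M(1/\xi)^{1/2}$. Summing over $z$,
$w$ and $j$, we see that, for a large enough absolute constant $A$,
the variable
$$\rho_0=\sup_{j\ge1}\ \max_{z\ne w\in\Lambda_j}
\bigl(|Z(z,w)|-A\xi j\bigr)^+$$
satisfies
\begin{equation}\label{rho}
\esp e^{\rho_0/2\xi}\le2M(1/\xi)^{1/2}<\infty .
\end{equation}
We also set $\rho=\rho_0+\xi\log(1/\xi)$.

\begin{lemma}\label{chain}
For all distinct $z$ and $w$ in $\C$,
$$|Z(z,w)|\le C\Bigl(\rho+\xi\log(1+|z|+|w|)
+\xi\log^+\frac1{|z-w|}\Bigr).$$
\end{lemma}

\begin{proof}
Let $z^k$ and $w^k$ be points of $2^{-k}\Z^2$ nearest to $z$ and $w$.
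Let $j\ge1$ be the least integer such that $2^j\ge1+|z|+|w|$ and
$e^{2\rho_0+2A\xi j}2^{-j}\le\xi|z-w|$. Then
$$j\le C\Bigl(\rho_0+\log\frac1\xi+\log(1+|z|+|w|)
+\log^+\frac1{|z-w|}\Bigr)$$
and $|z^j-w^j|=(1+O(\xi))|z-w|$. For $k\ge j$, both $z^k$ and
$z^{k+1}$ lie in $\Lambda_{k+1}$. As $D$ is continuous,
$$D(z,z^j)\le\sum_{k\ge j}e^{\rho_0+A\xi(k+1)}2^{1-k}
\le8\xi e^{-\rho_0-A\xi j}|z-w|\le C\xi D(z^j,w^j),$$
and likewise for $w$. Hence $|Z(z,w)|\le|Z(z^j,w^j)|+C\xi\le
\rho_0+A\xi j+C\xi$.
\end{proof}

\begin{lemma}\label{lenergy}
Let $P:[0,1]\to\C$ be a geodesic from $0$ to $1$ run at constant
$D$-speed, $\nu$ the Lebesgue measure on $[0,1]$, and $\mu$ its image
under $P$. Then $\en(\mu-\nu)\le C(\sqrt\rho+\rho)$.
\end{lemma}

\begin{proof}
Since $D(P(s),P(t))=|s-t|D(0,1)$, we have
$$g(s,t):=\log\frac{|P(s)-P(t)|}{|s-t|}=Z(0,1)-Z(P(s),P(t)).$$
Let $R=\max|P|\ge1$. Lemma~\ref{chain}, used with $s=0$, gives
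$\log R\le C\rho+C\xi\log(1+R)$, so $\log R\le C\rho$. Using the lemma
again, together with the inequality
$\log^+(1/|P(s)-P(t)|)\le|g(s,t)|+\log(1/|s-t|)$, we get
\begin{equation}\label{g}
|g(s,t)|\le C\rho+C\xi\log(1/|s-t|).
\end{equation}
In particular $\mu$ has finite energy. With
$V(z)=\int_0^1\log|z-t|\,\dif t$,
$$\en(\mu-\nu)=-\iint g(s,t)\,\dif s\,\dif t
+2\int_0^1\bigl(V(P(s))-V(s)\bigr)\dif s .$$
The first term is at most $C\rho$. If $\rho\ge1$, so is the second,
because $V(P(s))\le\log(1+R)$ and $V(s)\ge-2$.

If $\rho<1$, \eqref{g} gives $|P(s)|\le e^{C\rho}s^{1-C\xi}\le
s+C\rho$, and similarly $|1-P(s)|\le1-s+C\rho$. So, writing
$P(s)=x+iy$, we have $|x-s|\le C\rho$ and $y^2\le C\rho$. It remains
to notice that
\begin{gather*}
V(x+iy)-V(x)\le\frac12\int_\R\log(1+y^2/u^2)\,\dif u=\pi|y|,\\
V(x)-V(s)\le\int_0^1\log\Bigl(1+\frac{|x-s|}{|s-t|}\Bigr)\dif t
\le4\sqrt{|x-s|}.\qedhere
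\end{gather*}
\end{proof}

\begin{proposition}\label{closed}
For $q>0$, we have
$M(q)\le2\esp\exp\bigl(Cq^2\xi^2(\sqrt\rho+\rho)\bigr)$.
\end{proposition}

\begin{proof}
Choose an orthonormal basis $(e_k)$ for $\|\cdot\|_\nabla$ in
$C_c^\infty(\C)$. The coordinates $g_k$ of $h$ are independent
standard normal variables, and they determine $h$ modulo constants.
Fix $m$, and set $g=(g_1,\dots,g_m)$, $\varphi_x=\sum_{k\le m}x_ke_k$
for $x\in\R^m$, $h^m=h-\varphi_g$, and
$$F(x)=\log D_{h^m+\varphi_x}(0,1)-\xi\langle h^m+\varphi_x,\nu\rangle.$$
By (D3), $F$ is Lipschitz and depends only on $h^m$ modulo constants,
hence only on $(g_k)_{k>m}$. Thus $F$ is almost surely differentiable
at $g$, and $F(g)=Y$. Taking the geodesic of Lemma~\ref{lenergy} as a
competitor in (D3), we get
$$F(g+x)-F(g)\le\log\int e^{\xi\varphi_x}\dif\mu
-\xi\langle\varphi_x,\nu\rangle,$$
with equality at $x=0$. Therefore
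$\nabla F(g)\cdot x=\xi\langle\varphi_x,\mu-\nu\rangle$, and
$|\nabla F(g)|^2\le\xi^2\en(\mu-\nu)$ by~\eqref{energy}.

The Maurey--Pisier inequality \cite[Theorem~2.2]{Pi} states that a
Lipschitz function $F$ of a standard normal vector satisfies
$\esp e^{\pm q(F-\esp F)}\le\esp e^{\pi^2q^2|\nabla F|^2/8}$. Apply it
conditionally on $(g_k)_{k>m}$ and use Lemma~\ref{lenergy}. As
$m\to\infty$, the reversed martingale $\esp(Y\mid g_k,\,k>m)$ tends
almost surely to $\esp Y=0$, and Fatou's lemma concludes.
\end{proof}

\begin{corollary}\label{moments}
We have $\esp e^{\rho_0/2\xi}\le C$ and, for $0<q\le\xi^{-11/8}$,
$$M(q)\le C\xi^{-1/2}\exp(Cq^4\xi^5).$$
\end{corollary}

\begin{proof}
Proposition~\ref{closed}, Jensen's inequality and~\eqref{rho} give
$$M(1/\xi)\le C\esp e^{C\rho_0}
\le C\bigl(\esp e^{\rho_0/2\xi}\bigr)^{2C\xi}\le CM(1/\xi)^{1/2}.$$
Since $M(1/\xi)$ is finite, it is bounded, and the first claim follows
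from~\eqref{rho}. Consequently $\esp e^{\rho/2\xi}\le C\xi^{-1/2}$.
For the second claim, insert in Proposition~\ref{closed} the
inequalities $Cq^2\xi^2\sqrt\rho\le\rho/4\xi+C^2q^4\xi^5$ and
$Cq^2\xi^2\rho\le\rho/4\xi$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th1}]
Fix $R$, and replace $|z-w|$ by $\max(|z-w|,r)$ in the covariance
of~$h$, where $r\le1$. On $B_R^2$, the new kernel and its Lipschitz
constant are bounded by $C/r$, while its integral along any segment
has changed by at most $2r$. So, moving $z$ and $w$ by at most
$u\le1$ changes $X(z,w)$ by a variable of variance at most
$C(u/r+r)$. With $r=\sqrt u$, Kolmogorov's criterion provides a
continuous version of the Gaussian process~$X$.

There are $O(\xi^{-8})$ pairs of distinct points in
$\xi^2\Z^2\cap B_{R+1}$. By~\eqref{varH} and Corollary~\ref{moments}
with $q=\xi^{-5/4}$, with probability tending to~1 we have $\rho\le1$
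and, for all these pairs, $|H|\le C\log(1/\xi)$ and
$|Y|\le C\xi^{5/4}\log(1/\xi)$. Then \eqref{xiQ} and~\eqref{defY}
give, for these pairs,
$$D(z,w)-|z-w|^{\xi Q}=\xi X(z,w)+O\bigl(\xi^{5/4}\log(1/\xi)\bigr).$$
If two points of $B_R$ are moved to nearest points of this grid, the
left hand side changes by $O(\xi^{3/2})$, by Lemma~\ref{chain}. The
uniform continuity of $X$ on $B_{R+1}^2$ completes the proof.
\end{proof}

\section{The first generation of the cascade}\label{first}

In this section and the following one,
$$b=2^{\lceil\xi^{-1/2}\rceil},\qquad n=\log b,\qquad
\kappa=\frac\alpha3(2\pi)^{2/3}\xi^{4/3},\qquad\tau_*=\kappa n .$$
Thus $\kappa\sim c\gamma^{4/3}$, $n$ is of order $\xi^{-1/2}$, and
$\tau_*$ is of order $\xi^{5/6}$. This $b$ is small enough for the
exponentials in~\eqref{fixed} to be linearized, and large enough for
the $Y_j$ to be negligible compared with $\tau_*$. Note that $1/b$ is
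smaller than any power of $\xi$.

We say that a statement holds \emph{with overwhelming probability} if,
for every $K$, its probability is at least $1-b^{-K}$ when $\gamma$ is
small; the constants which it contains may depend on $K$.

\begin{lemma}\label{uniform}
Fix $R$. With overwhelming probability,
\begin{equation}\label{HY}
|\xi H(z,w)|\le C\sqrt\xi\quad\text{and}\quad|Y(z,w)|\le C\xi^{7/8}
\end{equation}
for all distinct $z,w\in b^{-3}\Z^2\cap B_R$, and
\begin{equation}\label{quasi}
\bigl|D(z,w)-|z-w|\bigr|\le C\sqrt\xi\,|z-w|+b^{-2}
\quad\text{for all }z,w\in B_R .
\end{equation}
\end{lemma}

\begin{proof}
There are $O(b^{12})$ pairs in~\eqref{HY}. For each of them
$\var H\le Cn$, and $M(\xi^{-11/8})\le e^{Cn}$ by
Corollary~\ref{moments}. A union bound gives~\eqref{HY}. The same
corollary shows that $\rho\le C\sqrt\xi$ with overwhelming
probability. Then Lemma~\ref{chain} gives $|Z(z,w)|\le C\sqrt\xi$ if
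$|z-w|\ge b^{-3}$, and $D(z,w)\le2|z-w|^{1-C\xi}\le b^{-2}$ otherwise.
\end{proof}

Let $\pol$ be the set of polygons with values in $b^{-3}\Z\cap[-1,1]$.
For $f\in\pol$, the linear part of~\eqref{fixed} involves the
additive Gaussian functional
$$G(f)=\xi\bigl(H(0,1)-\av H_j\bigr).$$

\begin{lemma}\label{coupling}
The Brownian motions in~\eqref{defB} can be coupled with $h$ so that,
with overwhelming probability, uniformly over the $f\in\pol$ such that
$\tau(f)\le1$,
$$G(f)=\sqrt{2\pi}\,\xi\,\B(f)+o\bigl(\tau(f)+\tau_*\bigr).$$
\end{lemma}

\begin{proof}
Let $h'$ be an independent copy of $h$. If $\chi$ is a finite linear
combination of indicators of triangles, set
$$\W(\chi)=(2\pi)^{-1/2}\bigl(\langle h,\partial_y\chi\rangle
+\langle h',\partial_x\chi\rangle\bigr).$$
By~\eqref{energy} and Plancherel's formula, $\var\W(\chi)=\int\chi^2$.
So $\W$ is a white noise, and
\begin{equation}\label{riesz}
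\var\langle h,\partial_y\chi\rangle\le2\pi\textstyle\int\chi^2 .
\end{equation}
For $0<j<b$, take for $\beta_j$ a continuous version of
$$t\mapsto\sqrt b\;\W\bigl(\ind_{\{|x-j/b|<1/2b\}}
(\ind_{\{y<t\}}-\ind_{\{y<0\}})\bigr).$$
These are independent Brownian motions. We have
$\B(f)=\W(\bar\chi)$, where $\bar\chi$ is the signed indicator of the
region between $[0,1]$ and the staircase of height $f_j$ over
$|x-j/b|<1/2b$. If $\chi$ is defined in the same way from the broken
line with vertices $z_j$, then $G(f)=\xi\langle h,\partial_y\chi\rangle$.

In the strip $j/b<x<(j+1)/b$, the function $\bar\chi-\chi$ equals
$\pm1$ on two triangles of total area $|v_j|/4b^2$ and vanishes
elsewhere. Hence $\langle h,\partial_y(\bar\chi-\chi)\rangle=\av\Delta_j$,
with $\var\Delta_j\le2|v_j|$ by~\eqref{riesz}. Also
$\langle h',\partial_x\bar\chi\rangle=\av v_jH'_j$, where $H'_j$ is the
mean of $h'$ on the $j$th vertical side of the staircase (0 if
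$v_j=0$), and $\var H'_j\le Cn$. The Gaussian variables $\Delta_j$ and
$H'_j$ depend only on $(j,f_j,f_{j+1})$, which takes $O(b^7)$ values.
So, with overwhelming probability, they all satisfy
$|\Delta_j|\le C\sqrt{n|v_j|}$ and $|H'_j|\le Cn$.

When $\tau=\tau(f)\le1$, Jensen's inequality gives
$\av|v_j|\le C\sqrt\tau$. Therefore
$$\bigl|G(f)-\sqrt{2\pi}\,\xi\,\B(f)\bigr|
\le C\bigl(\xi^{3/4}\tau^{1/4}+\xi^{1/2}\tau^{1/2}\bigr)
\le C\xi^{1/12}\bigl(\tau+\xi^{5/6}\bigr).\qedhere$$
\end{proof}

\begin{lemma}\label{brownian}
With overwhelming probability, uniformly in $E\in[\xi,1]$,
\begin{equation}\label{Phi}
\sqrt{2\pi}\,\xi\,\Phi(E)=(4+o(1))\,\tau_*^{3/4}E^{1/4},
\end{equation}
and there exists $f^*\in\pol$ such that $\tau(f^*)\le(1+o(1))\tau_*$
and $G(f^*)\ge(4-o(1))\tau_*$.
\end{lemma}

\begin{proof}
If $\dir(f)\le1$, then $\var\B(f)\le\max|f_j|\le1$. By the
concentration inequality for Gaussian suprema,
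$$\mathbb{P}\bigl(|\Phi(1)-\esp\Phi(1)|>n^{2/3}\bigr)
\le2\exp(-n^{4/3}/2).$$
By Brownian scaling, $\Phi(E)$ has the law of $E^{1/4}\Phi(1)$.
Together with~\eqref{opw}, this gives~\eqref{Phi} for all the powers
of $1-1/n$ lying in $[\xi/2,1]$, and then for all $E\in[\xi,1]$ by
monotonicity.

Define $f^*$ by rounding to $b^{-3}\Z$ the values of a polygon which
realizes $\Phi(\tau_*)$. Then $f^*\in\pol$ and
$\tau(f^*)\le\dir(f^*)\le\tau_*+O(b^{-2})$. With overwhelming
probability, no $\beta_j$ oscillates by more than $1/b$ between two
consecutive points of $b^{-3}\Z\cap[-1,1]$, so the rounding changes
$\B$ by at most $b^{-1/2}$. Now apply~\eqref{Phi} and
Lemma~\ref{coupling}.
\end{proof}

We say that $f\in\pol$ is \emph{efficient} if
$\sum_jD(z_j,z_{j+1})\le(1+\xi)D(0,1)$.

\begin{proposition}\label{onestep}
Fix $\delta>0$. With overwhelming probability, every efficient polygon
satisfies $|\tau(f)-\tau_*|\le\delta\tau_*$.
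\end{proposition}

\begin{proof}
We work on the events of the three preceding lemmas, with $R=2$. For
$f\in\pol$, set
$$L(f)=b^{\xi Q-1}\sum_jD(z_j,z_{j+1})
=\av W_j^{\xi Q}e^{\xi H_j+Y_j}.$$
We have $1\le W_j\le3b$, and on this range the derivative of
$t^{\xi Q}$ is $1+O(\sqrt\xi)$. So~\eqref{HY} gives
$$L(f)=1+\xi H(0,1)+\bigl(1+O(\sqrt\xi)\bigr)\tau(f)-G(f)+O(\xi^{7/8}).$$

Let $f$ be efficient, and write $\tau=\tau(f)$. By the triangle
inequality, $L(f)\le(1+\xi)L(f')$ for every $f'\in\pol$. The choice
$f'=0$ shows that $\tau\le C\sqrt\xi$. Since $\xi^{7/8}=o(\tau_*)$,
the choice $f'=f^*$ then gives
\begin{equation}\label{below}
G(f)-\tau\ge(3-o(1))\tau_* .
\end{equation}

To bound $G(f)$ from above, we remove the large slopes by the usual
maximal function truncation. Set $\theta=\xi^{1/8}$. Call an index
\emph{steep} if it belongs to an interval $I\subset\{0,\dots,b-1\}$
such that $\sum_{j\in I}|v_j|>\theta|I|$. For such an interval,
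$\sum_{j\in I}(W_j-1)\ge\theta^2|I|/3$ by convexity. The steep indices
can be covered by such intervals with multiplicity at most~2, so their
proportion is at most $6\tau/\theta^2<1$.

On each maximal run of steep indices, replace the slopes by their
mean. This does not lengthen the polygon. A run has a neighbor which
is not steep, so all the slopes are now at most $2\theta$ in absolute
value. After rounding the new heights, we get $\tilde f\in\pol$ with
$$\dir(\tilde f)\le E:=(1+\theta^2)\tau+\xi .$$
Only the sides with a steep index have moved, so~\eqref{HY} gives
$|G(f)-G(\tilde f)|\le C\sqrt\xi\,\tau/\theta^2=o(\tau)$. By
Lemma~\ref{coupling} and~\eqref{Phi},
$$G(f)\le\sqrt{2\pi}\,\xi\,\Phi(E)+o(\tau+\tau_*)
=4\tau_*^{3/4}\tau^{1/4}+o(\tau+\tau_*).$$
Comparing with~\eqref{below}, we see that $u=\tau/\tau_*$ satisfies
$3+u-4u^{1/4}\le o(1+u)$. The function $(3+u-4u^{1/4})/(1+u)$ is
continuous on $[0,\infty)$, positive except at $u=1$, and tends to~1
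at infinity. Hence $|u-1|\le\delta$ for small $\gamma$.
\end{proof}

\section{Proof of Theorem~\ref{th2}}\label{iterate}

Fix $\delta\in(0,1/4)$, and set
$$b_1=\xi^2b,\qquad b_2=\xi^{-2}b,\qquad d_\pm=1+(1\pm3\delta)\kappa .$$
Both $\log b_1$ and $\log b_2$ are equivalent to $n$, so
\begin{equation}\label{powers}
b_1^{d_+-1}=1+(1+3\delta+o(1))\tau_*,\qquad
b_2^{d_--1}=1+(1-3\delta+o(1))\tau_* .
\end{equation}
Let $N(A,r)$ be the least number of sets of diameter at most $r$ which
cover~$A$. In this section, distances and diameters are Euclidean
unless $D$ is mentioned.

Let $\good$ be the event that the metric $\widetilde D=D/D(0,1)$ has
the following three properties.
\begin{enumerate}
\item[(G1)] $\bigl|\widetilde D(z,w)-|z-w|\bigr|\le
\xi^{1/3}|z-w|+2b^{-2}$ for all $z,w\in B_6$.
\item[(G2)] If $\bar z,\bar w\in b^{-3}\Z^2\cap B_3$,
$0<|\bar z-\bar w|\le2$, and $S(u)=\bar z+(\bar w-\bar z)u$, then
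every polygon which is efficient for
$\widetilde D(S\,\cdot,S\,\cdot)$ satisfies
$|\tau(f)-\tau_*|\le\delta\tau_*$.
\item[(G3)] The $\widetilde D$-diameter of $B_6$ is less than
$\widetilde D(B_6,\partial B_{20})$.
\end{enumerate}
This event has overwhelming probability. Indeed, (G1) and (G3) follow
from~\eqref{quasi} with $R=20$, and (G2) follows from (D4) and
Proposition~\ref{onestep}, applied to $O(b^{12})$ similarities.

Conditions (G1) and (G2) involve only points of $B_6$. Under (G3), $D$
coincides on $B_6$ with the internal metric of the open disc $U$ of
radius~20, and (G3) itself can be read from this internal metric. So,
by (D2) and (D3), $\good$ is determined by $h|_U$ modulo constants.

\begin{proposition}\label{cover}
Assume that $\good$ holds. Let $P$ be a subarc of a near-geodesic
$P^*$, with endpoints $z,w\in B_2$.
\begin{enumerate}
\item If $|z-w|\le1$, then $N(P,1/b_1)\le b_1^{d_+}$.
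\item If $|z-w|=1$, then $P\setminus\{z,w\}$ contains at least
$b_2^{d_-}$ points at distance more than $1/b_2$ from one another and
from every point of $P^*\setminus P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lengths are measured with $\widetilde D$. Set $\ell=|z-w|\le1$. By
(G1), $P$ has length at most $\ell+o(1)$, so it stays in $B_4$. If
$\ell\le1/2$, cutting $P$ into $\lfloor b_1\rfloor$ arcs of equal
length proves~(1). Assume therefore that $\ell>1/2$.

Let $\bar z$ and $\bar w$ be points of $b^{-3}\Z^2$ nearest to $z$ and
$w$, and let $S$ be as in (G2). Set $x_0=z$, $x_b=w$ and, for $0<j<b$,
let $x_j$ be the first point of $P$ on the line $S(j/b+i\R)$. These
points are met in order. By (G1), they are within $o(1)$ of $[z,w]$.
So there is $f\in\pol$ such that $|Sz_j-x_j|\le2b^{-3}$ for all $j$.
Then
$$\sum_j\widetilde D(Sz_j,Sz_{j+1})
\le(1+\xi/2)\widetilde D(z,w)+O(1/b)
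\le(1+\xi)\widetilde D(\bar z,\bar w),$$
and (G2) applies to $f$. With $\ell_j=|x_{j+1}-x_j|$ and
$\tau=\tau(f)$, we thus have
\begin{equation}\label{chords}
\ell_j=\frac{\ell W_j}{b}+O(b^{-3}),\qquad
\sum_j\ell_j=\ell(1+\tau)+O(b^{-2}),\qquad
|\tau-\tau_*|\le\delta\tau_* .
\end{equation}
Let $P_j$ be the arc of $P$ from $x_j$ to $x_{j+1}$.

(1) Call $P_j$ short if $W_j\le2$, and long otherwise. By (G1), a
short arc has diameter at most $3/b$. For a long arc
$W_j\le2(W_j-1)$, so the corresponding $\ell_j$ add up to $O(\tau_*)$.
Run through each $P_j$ at constant speed, in time $\ell_j$ if it is
short and in time $(1+3\xi^{1/3})\ell_j$ if it is long. Within a long
arc, (G1) gives $|P(s)-P(t)|\le|s-t|+3b^{-2}$. Since every $P_j$ takes
time at least $\ell_j$, it follows that
$$|P(s)-P(t)|\le|s-t|+6/b\quad\text{for all $s$ and $t$}.$$
The total time is at most $1+\tau+o(\tau_*)$. Divide it into intervals
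of duration at most $1/b_1-6/b=(1-6\xi^2)/b_1$. This gives
$N(P,1/b_1)\le b_1(1+\tau+o(\tau_*))$, which is at most $b_1^{d_+}$
by~\eqref{powers}.

(2) Set $r=1/b_2$. The orthogonal projection of $P_j$ on the line
through $x_j$ and $x_{j+1}$ contains $[x_j,x_{j+1}]$. So we can choose
at least $(\ell_j-4r)/((1+\xi)r)$ points of $P_j$ whose projections
are at least $(1+\xi)r$ apart and at distance at least $2r$ from $x_j$
and $x_{j+1}$. Let $x$ be one of them, and let
$x'\in P^*\setminus P_j$. The arc from $x$ to $x'$ contains $x_j$ or
$x_{j+1}$, so its length is at least $(2-o(1))r$. As $P^*$ is a
near-geodesic, $\widetilde D(x,x')\ge(2-o(1))r$, and (G1) forces
$|x-x'|>r$. By~\eqref{chords} and~\eqref{powers}, the total number of
chosen points is at least $b_2(1+\tau-O(\xi))\ge b_2^{d_-}$.
\end{proof}

For $r>0$, we call \emph{$r$-squares} the closed squares of side $r/2$
centered on $(r/2)\Z^2$ which tile the plane. The $r$-square of center
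$x$ is \emph{good} if $\good$ holds for the field $h(x+r\,\cdot)$, and
\emph{bad} otherwise. By (D4), Proposition~\ref{cover} applies around
a good square after rescaling. A geodesic is free to seek out the bad
squares, so we have to show that no connected set meets many of them.

\begin{lemma}\label{indep}
For every $r$, the probability that $m$ given distinct $r$-squares are
all bad is at most $b^{-30m}$.
\end{lemma}

\begin{proof}
We use the Gaussian form of the Brascamp--Lieb inequality
\cite[Theorem~1]{CDP}: if $X_1,\dots,X_m$ are jointly Gaussian
centered vectors such that
$\var(\sum_ka_k\cdot X_k)\le p\sum_k\var(a_k\cdot X_k)$ for all
vectors $a_k$, then $\esp\prod_kF_k(X_k)\le\prod_k\|F_k(X_k)\|_p$ for
all non-negative measurable functions $F_k$.

Let $U_1,\dots,U_m$ be the open discs of radius $20r$ concentric with
the squares. No point belongs to more than $81^2$ of them; set
$p=2\cdot81^2$. Let $\nu_k\in C_c^\infty(U_k)$ have integral~0, and
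let $\varphi\in C_c^\infty(\C)$. Extending $\varphi|_{U_k}$ by
inversion in $\partial U_k$ gives a Lipschitz function $\varphi_k$
with $\int|\nabla\varphi_k|^2=2\int_{U_k}|\nabla\varphi|^2$. Hence
$$\Bigl|\sum_k\langle\varphi,\nu_k\rangle\Bigr|
\le\sum_k\|\varphi_k\|_\nabla\,\en(\nu_k)^{1/2}
\le\sqrt p\,\|\varphi\|_\nabla\Bigl(\sum_k\en(\nu_k)\Bigr)^{1/2},$$
that is, $\en(\sum_k\nu_k)\le p\sum_k\en(\nu_k)$. The inequality above
therefore applies when $X_k$ consists of finitely many variables
$\langle h,\nu_k\rangle$. By martingale convergence, it extends to
bounded functions of $h|_{U_k}$ modulo constants. The probability to
be estimated is thus at most $(1-\mathbb{P}(\good))^{m/p}$, and
$1-\mathbb{P}(\good)\le b^{-30p}$ for small $\gamma$.
\end{proof}

The next count is of the kind used for greedy lattice
animals~\cite{CGGK}.

\begin{lemma}\label{animals}
Let $a\in\{b_1,b_2\}$ and $r_k=a^{-k}$. Almost surely, for every $R$
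and all large enough $k$, every connected set $A\subset B_R$ meets at
most $b^{-10}N(A,r_k)+k$ bad $r_k$-squares.
\end{lemma}

\begin{proof}
We may take $R$ to be an integer. The $r_k$-squares which meet $A$
number at most $16N(A,r_k)$, and they form a connected graph when
intersecting squares are joined. Suppose that exactly $m$ of them are
bad, with $m>b^{-10}N(A,r_k)+k$. Walking around a spanning tree lists
the bad ones in such a way that the successive displacements
$u_2,\dots,u_m\in\Z^2$, in units of $r_k/2$, satisfy
$\sum_l|u_l|\le Tm$, where $T=Cb^{10}$. The number of such sequences
is at most
$$e^m\Bigl(\sum_{u\in\Z^2}e^{-|u|/T}\Bigr)^{m-1}\le(CT^2)^m\le b^{21m}.$$
As $a\le b^2$, there are at most $CR^2b^{4k}$ choices for the first
square. By Lemma~\ref{indep}, the probability that such a set $A$
exists is at most $CR^2b^{4k}\sum_{m>k}b^{-9m}$. This is summable
in~$k$.
\end{proof}

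\begin{proof}[End of the proof of Theorem~\ref{th2}]
We work on the almost sure events of Lemma~\ref{animals}. Let
$P\subset B_R$ be a near-geodesic, and write $N_k=N(P,r_k)$. Below,
$k$ exceeds the threshold of that lemma, which does not depend on $P$.

For the upper bound, take $a=b_1$ and cover $P$ by $N_k$ closed
subsets of diameter at most $r_k$. If one of them meets a good
$r_k$-square, the first part of Proposition~\ref{cover} applies to the
arc of $P$ between its first and last points. Otherwise it is
contained in the union of the bad squares which meet $P$, and each of
these can be covered by $Ca^2$ sets of diameter $r_{k+1}$. Therefore
$$N_{k+1}\le a^{d_+}N_k+Ca^2(b^{-10}N_k+k)\le(a^{d_+}+1)N_k+Ca^2k .$$
It follows that
$\overline{\dim}_MP\le\log(a^{d_+}+1)/\log a\le1+(1+4\delta)\kappa$.

For the lower bound, take $a=b_2$. Follow $P$ until it first lies in a
good $r_k$-square, cut off the shortest arc of diameter $r_k$ starting
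there, and repeat from the end of this arc. This produces $m$ arcs of
diameter $r_k$ and possibly a last, smaller one. The rest of $P$ lies
in bad squares, so $N_k\le m+1+b^{-10}N_k+k$. Each of the $m$ arcs has
a subarc whose endpoints are at distance exactly $r_k$, to which the
second part of Proposition~\ref{cover} applies. Hence
$$N_{k+1}\ge a^{d_-}m\ge a^{d_-}\bigl((1-b^{-10})N_k-k-1\bigr).$$
With $d=1+(1-4\delta)\kappa$, we conclude that
\begin{equation}\label{growth}
N_k\ge2b^{10}k\quad\Longrightarrow\quad N_{k+1}\ge a^dN_k .
\end{equation}
This holds for every subarc of $P$ as well.

We finish with a Cantor construction, as in~\cite{AB}. Set
$s_l=r_{l^2}$, and let $P'$ be a subarc of $P$ of diameter $s_l$, with
$l$ large. Since $P'$ is connected,
$N(P',r_k)\ge a^{k-l^2}\ge2b^{10}k$ for all $k\ge l^2+\sqrt l$.
By~\eqref{growth},
$$N(P',s_{l+1})\ge a^{d(2l-\sqrt l)}.$$
So $P'$ contains at least $C^{-1}a^{d(2l-\sqrt l)}$ points at mutual
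distances at least $3s_{l+1}$. It therefore contains as many subarcs
of diameter $s_{l+1}$ at mutual distances at least $s_{l+1}$.

Iterate this from one subarc of $P$, to which we give mass~1, sharing
the mass of each arc equally among its subarcs. This defines a
probability measure on $P$. The selected arcs of diameter $s_l$ are at
mutual distances at least $s_l$, and each has mass at most
$a^{-dl^2+C'l^{3/2}}$, where $C'$ does not depend on $l$. A set $A$
with $s_{l+1}\le\diam A<s_l$ meets at most one of them. So, for every
$d'<d$, its mass is at most $(\diam A)^{d'}$ when $l$ is large. By the
mass distribution principle, $\dim_HP\ge d$.

Since $\kappa\sim c\gamma^{4/3}$ and $\delta$ is arbitrarily small,
\eqref{main} follows.
\end{proof}

\section{Geodesics of other fields}\label{other}

Because Theorem~\ref{th2} covers near-geodesics, it is insensitive to
continuous perturbations of the field, even if they depend on $h$ or
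make its law singular.

\begin{corollary}
Let $\varepsilon$ and $\gamma$ be as in Theorem~\ref{th2}. Almost
surely, for every continuous function $\varphi$, every non-constant
geodesic $P$ of $D_{h+\varphi}$ satisfies~\eqref{main}.
\end{corollary}

\begin{proof}
By (D1) and compactness, if a subarc of $P$ is small enough, there is
a disc on which $\varphi$ oscillates by at most $1/4$ and which
contains both this subarc and the $D$-geodesics between its endpoints
$z$ and $w$. By (D3), the $D$-length of the subarc is then at most
$e^{\xi/4}D(z,w)\le(1+\xi/2)D(z,w)$. So $P$ is a finite union of
near-geodesics of $D$.
\end{proof}

\begin{remark}
Theorem~\ref{th2} is an asymptotic statement. It does not give the
exact dimension for any fixed $\gamma$, and we know of no closed form
for $\alpha$.
\end{remark}

\end{document}
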